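\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem*{example}{Example}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\ip{\langle}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{b^{(2)}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}

\title{The Singer conjecture for branched covers and pinched manifolds}
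\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove the Singer conjecture for Gromov--Thurston branched covers of every degree, provided that the branch locus lies in an embedded totally geodesic hypersurface, as it does in the original construction.
We also prove it for every closed $n$-manifold with sectional curvature in $[-1-\eps_n,-1]$, where $\eps_n>0$ depends only on $n$.
\end{abstract}

\section{Introduction}
A closed aspherical $n$-manifold satisfies the Singer conjecture if its $L^2$-Betti numbers $\bt_j$ are zero for all $j\neq n/2$.
Dodziuk \cite{dodziuk} verified this for hyperbolic manifolds.
Donnelly and Xavier \cite{dx} extended the vanishing to strongly pinched negative curvature, except in the degrees $(n\pm1)/2$ when $n$ is odd.
Later refinements such as \cite{jx,ds} do not reach these two degrees in variable curvature, and Gromov \cite[p.~152]{gromov} pointed to the odd dimensional, strongly pinched branched covers of \cite{gt} as possible counterexamples.

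Avramidi, Okun and Schreve \cite{aos} ruled out many of these.
For the cyclic branched covers in the example below, they proved the conjecture when the base has virtually special fundamental group and the degree is prime to an integer depending on the base and the hypersurfaces.
In even dimensions they need neither restriction.
More recently, they obtained a general mod $p$ inequality for branched covers of $p$-power degree \cite{aos2}, and a proof of the conjecture in dimension four was announced in \cite{four}.
In this paper we remove both restrictions in all dimensions.
We then show that there are no sufficiently pinched counterexamples at all, whether or not they are branched covers.

\subsection*{Gromov--Thurston branched covers}
Let $M$ be a closed hyperbolic manifold of dimension $n\geq3$, and let $V\subset M$ be a totally geodesic submanifold of codimension two.
Totally geodesic submanifolds are always closed and embedded, and may be disconnected.
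A \emph{cover branched along $V$} is a map of closed manifolds $\widehat M\to M$ which is a finite covering over $M-V$, and which has the form $(x,z)\mapsto(x,z^m)$ in suitable coordinates $\R^{n-2}\times\mathbb C$ near each point above $V$.
The cover need not be regular, and the \emph{local degree} $m$ may vary from one component of the preimage of $V$ to another.
The pulled back metric is locally CAT$(-1)$, so $\widehat M$ is aspherical.

\begin{example}
Suppose that $M$ is oriented and that $V$ is the transverse intersection of two separating, totally geodesic hypersurfaces $V_1$ and $V_2$.
Then $V$ bounds a half of $V_1$.
Cutting $M$ open along this half and gluing $d$ copies of the result in a cycle produces a $d$-fold cyclic cover branched along $V$.
These are the manifolds treated in \cite{aos}.
The following theorem applies to all of them, with $S=V_1$.
\end{example}

\begin{maintheorem}\label{A}
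Let $M$ be a closed hyperbolic $n$-manifold, and let $V\subset S\subset M$ be totally geodesic submanifolds of codimensions two and one.
Then every cover $\widehat M\to M$ branched along $V$ has
\[
\bt_{j}(\widehat M)=0\quad\text{for all } j\neq n/2.
\]
\end{maintheorem}

\subsection*{Pinched manifolds}
Our second theorem involves neither hypersurfaces nor a hyperbolic base.

\begin{maintheorem}\label{B}
For every $n\geq 2$ there is an $\eps_n>0$ such that every closed Riemannian $n$-manifold $N$ with sectional curvature $-1-\eps_n\leq K\leq-1$ has
\[
\bt_{j}(N)=0\quad\text{for all } j\neq n/2.
\]
\end{maintheorem}

This applies, for instance, to the sufficiently pinched manifolds produced by Ontaneda's Riemannian hyperbolization \cite{ontaneda}.
It also handles arbitrary totally geodesic branch loci with a wide collar.

\begin{corollary*}
For every $n\geq3$ there is a constant $c_n$ with the following property.
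If $d\geq2$ and the normal injectivity radius of $V\subset M^n$ is at least $c_n\log d$, then every cover branched along $V$ with local degrees at most $d$ satisfies the Singer conjecture.
\end{corollary*}

\begin{remark}
The new case of Theorem~\ref{B} is $n=2k+1$ and $j=k,k+1$.
It does not follow from curvature bounds on the universal cover alone.
For every $\eps>0$, Anderson \cite{anderson} constructed complete, simply connected $(2k+1)$-manifolds with $-1-\eps\leq K\leq-1$ that carry non-zero $L^2$-harmonic $k$-forms.
Our proof uses the compact quotient in an essential way.
\end{remark}

\section{Proof for branch loci in a hypersurface}\label{hypersurface}
This section contains the proof of Theorem~\ref{A}.
We first show that when a space is cut in two along a $\pi_1$-injective subspace, each of its $L^2$-Betti numbers is at most the average of the corresponding numbers for the doubles of the two pieces.
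We then cut $\widehat M$ so that one double is hyperbolic and the other is assembled from circle bundles and products.

\subsection*{Mayer--Vietoris on a tree}
Our reference for $L^2$-Betti numbers is \cite[Chapter 1]{luck}.
For a disconnected finite complex, $\bt_j$ denotes the sum over the components.
Let $Y=Y_1\cup_ZY_2$ be a finite complex, written as a union of two subcomplexes with intersection $Z$.
Assume that the splitting is \emph{$\pi_1$-injective}, meaning that each component of $Z$ is $\pi_1$-injective in both $Y_1$ and $Y_2$.

Suppose for the moment that $Y$ is connected, and put $G=\pi_1Y$.
The components of the preimages of $Y_1$ and of $Y_2$ in $\widetilde Y$ are the vertices $v$ of the Bass--Serre tree, and the components of the preimage of $Z$ are its edges $e$.
All these components are simply connected.
Let $H_v$ and $H_e$ be their reduced $L^2$-cohomology groups in degree $j$.
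Restriction, with the sign $+$ on the $Y_1$ side and $-$ on the $Y_2$ side, defines a map of Hilbert $G$-modules
\[
\Delta:\bigoplus_vH_v\to\bigoplus_eH_e,
\]
where the sums are Hilbert sums.
Put $\kappa_j(Y)=\dim_G\ker\Delta$, and extend this additively to disconnected $Y$.
The weakly exact Mayer--Vietoris sequence \cite[Theorem 1.21]{luck} gives
\begin{equation}\label{mv}
\bt_j(Y)=\kappa_j(Y)+\kappa_{j-1}(Y)+\bt_{j-1}(Z)-\bt_{j-1}(Y_1)-\bt_{j-1}(Y_2).
\end{equation}
In particular, if $Z$ is $L^2$-acyclic, then $\bt_j(Y)=\bt_j(Y_1)+\bt_j(Y_2)$.

A \emph{system} $U$ on $Z$ is a choice, for each component $Z_0$ of $Z$, of a closed $\pi_1Z_0$-invariant subspace of the $j$-th reduced $L^2$-cohomology of $\widetilde Z_0$.
Let $\dim U$ be the sum of the von Neumann dimensions of these subspaces.
A system determines subspaces $U_e\subset H_e$, and hence subspaces
\[
U_v=\{s\in H_v : s|_e\in U_e\text{ for all edges $e$ at $v$}\}.
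\]
Choose one vertex $v$ above each component of $Y_i$, and let $d_i(U)$ be the sum of the dimensions $\dim_{G_v}U_v$ over the stabilizers $G_v$.
The number $d_i(U)$ depends only on $U$ and the pair $(Y_i,Z)$, and not on the other piece.

The next lemma is a von Neumann version of Friedman's maximum excess of a sheaf on a graph \cite{friedman}.
It is also related to Linnell's use of trees in the Atiyah conjecture \cite{linnell} and to Aomoto's formula for the point spectrum of a periodic tree \cite{aomoto,bgm}.

\begin{lemma}\label{excess}
We have
\[
\kappa_j(Y)=\max_U\big(d_1(U)+d_2(U)-\dim U\big),
\]
where $U$ ranges over all systems on $Z$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is connected.
For any system $U$, the map $\Delta$ restricts to $\Delta_U:\bigoplus U_v\to\bigoplus U_e$.
The domain has $G$-dimension $d_1(U)+d_2(U)$ and the target has $G$-dimension $\dim U$, so
\[
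\kappa_j(Y)\geq\dim_G\ker\Delta_U\geq d_1(U)+d_2(U)-\dim U.
\]
It remains to find a system for which $\ker\Delta_U=\ker\Delta$ and $\Delta_U$ has dense image.

If $s=(s_v)\in\ker\Delta$, then the restrictions of $s$ to an edge $e$ from its two endpoints agree.
Call this common restriction $s_e$, and let $U_e$ be the closure of $\{s_e:s\in\ker\Delta\}$.
These subspaces are permuted by $G$, so they come from a system $U$.
By construction $\ker\Delta_U=\ker\Delta$.

Suppose that $c=(c_e)\in\bigoplus U_e$ is orthogonal to the image of $\Delta_U$.
Given $s\in\ker\Delta$, put $f(e)=\ip{s_e,c_e}$.
Both $(s_e)$ and $(c_e)$ are square summable, so $f$ is absolutely summable.
For each vertex $v$, the vector whose only non-zero entry is $s_v$ lies in the domain of $\Delta_U$, and therefore
\[
\sum_{e\ni v}f(e)=0.
\]
Remove an edge $e_0$ from the tree, and add these equations over all the vertices in one of the two resulting components, with the sign $+$ above $Y_1$ and $-$ above $Y_2$.
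The sum converges absolutely and every edge other than $e_0$ cancels, so $f(e_0)=0$.
Since $s$ was arbitrary, $c_{e_0}$ is orthogonal to $U_{e_0}$.
Thus $c=0$, and $\Delta_U$ has dense image.
\end{proof}

\subsection*{The doubling inequality}
Write $DY_i=Y_i\cup_ZY_i$ for the double of $Y_i$ along $Z$.

\begin{proposition}\label{doubling}
For every $\pi_1$-injective splitting $Y=Y_1\cup_ZY_2$ and every $j$,
\[
\bt_j(Y)\leq\tfrac12\big(\bt_j(DY_1)+\bt_j(DY_2)\big).
\]
\end{proposition}
\begin{proof}
Let $U$ attain the maximum in Lemma~\ref{excess} for $Y$.
Using the same system for the two doubles, we get
\[
2\kappa_j(Y)=\big(2d_1(U)-\dim U\big)+\big(2d_2(U)-\dim U\big)\leq\kappa_j(DY_1)+\kappa_j(DY_2).
\]
The same holds in degree $j-1$.
Now compare \eqref{mv} for $Y$, $DY_1$ and $DY_2$.
\end{proof}

\subsection*{Cutting the branched cover}
Let $T$ be a closed tubular neighborhood of $S$, and let $M'$ be the closure of $M-T$.
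Let $Y_1$, $Y_2$ and $Z$ be the preimages in $\widehat M$ of $M'$, $T$ and $\partial T$, respectively.

The manifold $M'$ is diffeomorphic to $M$ cut open along $S$, and $Y_1\to M'$ is an unbranched cover.
So $Y_1$ has a hyperbolic metric with totally geodesic boundary $Z$.
It follows that $Z$ is $\pi_1$-injective in $Y_1$ and that $DY_1$ is a closed hyperbolic manifold.
By \cite{dodziuk},
\begin{equation}\label{first}
\bt_j(DY_1)=0\quad\text{for }j\neq n/2.
\end{equation}
The composition $Z\to Y_2\to T$ is a covering of $\partial T$ followed by the inclusion of the boundary of an interval bundle.
It is $\pi_1$-injective on each component, so $Z$ is $\pi_1$-injective in $Y_2$ as well.

\subsection*{$L^2$-Betti numbers of the second double}
The double $DT$ is a circle bundle over $S$, and $DY_2\to DT$ is branched along two copies of $V$.
Let $S'$ be a closed tubular neighborhood of $V$ in $S$, and let $S''$ be the closure of its complement in $S$.
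Taking the preimages of $S'$, $S''$ and $\partial S'$ under $DY_2\to DT\to S$ gives a splitting
\[
DY_2=Y'\cup_{Z'}Y''.
\]
There is no branching over $S''$, so $Y''$ and $Z'$ are finite covers of circle bundles over the aspherical manifolds $S''$ and $\partial S'$.
Their components are aspherical, and their fundamental groups have infinite cyclic normal subgroups.
By a theorem of Cheeger and Gromov \cite[Theorem 1.44]{luck}, such spaces are $L^2$-acyclic.
Since $\partial S'$ is $\pi_1$-injective in the aspherical manifold $S$, the map $Z'\to DT$ is $\pi_1$-injective on each component.
So the splitting is $\pi_1$-injective, and $\bt_j(DY_2)=\bt_j(Y')$.

To compute the right side, we treat the components of $V$ one at a time.
Pass to a finite cover $V'$ of such a component over which the normal line bundles of $V\subset S$ and $S\subset M$ are trivial.
The part of $DT$ over $S'$ pulls back to $V'\times A$, where $A$ is an annulus, and the branch locus pulls back to $V'\times\{a_1,a_2\}$ for two points $a_1,a_2\in A$.
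The branched cover of $V'\times A$ is determined by an action of $\pi_1V'\times\pi_1(A-\{a_1,a_2\})$ on a finite set.
After passing to a further finite cover, we may assume that $\pi_1V'$ acts trivially.
Thus the corresponding part of $Y'$ is finitely covered by $V'\times\Sigma$, where $\Sigma$ is a branched cover of $A$.

Each component of $\Sigma$ is a surface with boundary and with $\chi\leq0$, so $\bt_j(\Sigma)=0$ for $j\neq1$.
The manifold $V'$ is a circle or a closed hyperbolic manifold, so $\bt_j(V')=0$ for $j\neq(n-2)/2$.
The K\"unneth formula and multiplicativity in finite covers \cite[Theorem 1.35]{luck} now give
\begin{equation}\label{second}
\bt_j(DY_2)=0\quad\text{for }j\neq n/2.
\end{equation}
Theorem~\ref{A} follows from \eqref{first}, \eqref{second} and Proposition~\ref{doubling}. \qed

\section{Remarks}
\subsection*{Fractional cone angles}
Gromov and Thurston also consider the following manifolds.
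Suppose that a dihedral group of order $2m$ acts on $M$ as an isometric reflection group, and that its fundamental chamber has two (possibly disconnected) faces, meeting along $V$ at the angle $\pi/m$.
Arranging $2i$ copies of the chamber around $V$ gives a manifold $M_i$ with cone angle $2\pi i/m$.
We claim that $M_i$ satisfies the Singer conjecture for every $i\geq m$.

For $i>m$, cut $M_i$ along two walls into chains of $i-1$ and $i+1$ chambers.
Both chains have angle at least $\pi$ along $V$.
Their common boundary is therefore locally convex in the locally CAT$(-1)$ space $M_i$, and so it is $\pi_1$-injective.
The two doubles are $M_{i-1}$ and $M_{i+1}$.
By Proposition~\ref{doubling}, the non-negative sequence $\bt_j(M_i)$, $i\geq m$, is convex.
If $j\neq n/2$, then it vanishes at all multiples of $m$ by Theorem~\ref{A}, so it vanishes identically.

\subsection*{Branch loci with a wide collar}
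The corollary follows from Theorem~\ref{B} by the smoothing argument of \cite{gt}, which we recall.
Put $R=c_n\log d$, with $c_n$ large.
On the tube of radius $R$ about a component of the preimage of $V$ with local degree $m$, the pulled back metric is locally
\[
d\rho^2+\cosh^2(\rho)\,g_V+u(\rho)^2d\theta^2,\qquad\theta\in\R/2\pi m\mathbb Z,
\]
with $u=\sinh\rho$.
Replace $u$ by $e^{\phi(\rho)}\sinh\rho$, where $\phi=-\log m$ on $[0,1]$, $\phi=0$ on $[R-1,R]$, and $\abs{\phi'}+\abs{\phi''}=O(1/c_n)$.
The new metric is smooth.
The eigenvalues of its curvature operator are $-1$, $-u''/u$ and $-(u'/u)\tanh\rho$, all of which are $-1+O(1/c_n)$.
So Theorem~\ref{B} applies after rescaling.

\subsection*{Remaining cases}
We do not settle the case of a totally geodesic branch locus that neither lies in an embedded totally geodesic hypersurface nor has a wide collar.
Also, Theorem~\ref{B} is proved by contradiction, and we do not compute $\eps_n$.

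\section{Harmonic forms in pinched curvature}\label{forms}
This section contains the estimates needed for Theorem~\ref{B}.
They say that, on average with respect to a suitable weight, the translates of an $L^2$-harmonic $k$-form on a strongly pinched $(2k+1)$-manifold look like constant forms on the upper half-space.
We start from the integral identity of Donnelly and Xavier \cite{dx} and the Bochner formula.

\subsection*{Setup}
Let $n=2k+1\geq3$, and let $N$ be a closed, connected, oriented $n$-manifold with $-1-\eps\leq K\leq-1$, where $0<\eps\leq1$.
Let $X$ be its universal cover and $\Gamma=\pi_1N$.
We identify vectors with $1$-forms, and $\Gamma$-invariant objects on $X$ with objects on $N$.
The positive constants $c$ and $C$, and the constants implicit in $O(\cdot)$, depend only on $n$ and on any subscripts shown.
They may change from line to line.

Assume that $\bt_k(N)\neq0$.
By the $L^2$-Hodge--de Rham theorem \cite[Theorem 1.59]{luck}, there is a non-zero, real, square integrable $k$-form $\omega$ on $X$ that is closed and coclosed.
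Fix an orbit $\cY=\Gamma y_0\subset X$, and for $y=gy_0$ put
\[
\omega_y=g_*\omega,\qquad r_y=d(y,\cdot),\qquad\nu_y=\nabla r_y,\qquad\sigma_y=\coth r_y-1>0.
\]
By Hessian comparison, the eigenvalues of $\nabla\nu_y$ on $\nu_y^\perp$ lie between $\coth r_y$ and $\sqrt{1+\eps}\coth(\sqrt{1+\eps}\,r_y)\leq\coth r_y+\eps$.
So for unit vectors $e$,
\begin{equation}\label{hessian}
\nabla_e\nu_y=(1+\sigma_y)\big(e-\ip{e,\nu_y}\nu_y\big)+O(\eps).
\end{equation}
The metric on $X$ is uniformly H\"older $C^{1}$ in harmonic coordinates \cite{jk}, so the interior Schauder estimates for $d+d^*$ give
\begin{equation}\label{elliptic}
\sup_{B(x,1)}\big(\abs{\omega_y}^2+\abs{\nabla\omega_y}^2\big)\leq C\int_{B(x,2)}\abs{\omega_y}^2
\end{equation}
for all $x\in X$.
The function
\[
h=\sum_{y\in\cY}\abs{\omega_y}^2
\]
descends to $N$ and has $\int_Nh=\int_X\abs{\omega}^2$.
By \eqref{elliptic}, it is of class $C^1$.

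\subsection*{Plane waves}
A \emph{plane wave} on $\HH^n$ is a pair $(\nu,\alpha)$ of the following kind.
The unit vector field $\nu$ points away from a point $\xi\in\partial\HH^n$, called the \emph{source}, and $\alpha$ is a $k$-form with constant coefficients in an upper half-space model in which $\xi=\infty$.
Plane waves satisfy
\begin{equation}\label{wave}
\nabla_e\nu=e-\ip{e,\nu}\nu,\qquad\nabla_e\alpha=-L_e\alpha,
\end{equation}
where
\[
L_e\alpha=k\ip{e,\nu}\alpha+\nu\wedge\iota_e\alpha-e\wedge\iota_\nu\alpha.
\]
Indeed, let $t$ be the height in the half-space.
The orthonormal frame $e_i=t\partial_i$, $\nu=-t\partial_t$ is parallel along $\nu$, and has $\nabla_{e_i}\nu=e_i$ and $\nabla_{e_i}e_l=-\delta_{il}\nu$.
In this frame, the coefficients of $\alpha$ are constant multiples of $t^k$.

On $X$, define $L_e$ using $\nu_y$, and put $\cD_e\omega_y=\nabla_e\omega_y+L_e\omega_y$.
We measure errors with the integrable function on $N$ given by
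\[
E=\sum_{y\in\cY}\big(\abs{\cD\omega_y}^2+\abs{\iota_{\nu_y}\omega_y}^2+\sigma_y\abs{\omega_y}^2\big).
\]

\begin{lemma}\label{fields}
There are bounded vector fields $P$ and $Q$ on $N$ such that
\[
\dv P\geq-C\eps h\qquad\text{and}\qquad\dv(P+Q)\geq E-C\eps h
\]
in the sense of distributions, and such that
\[
\abs{\nabla h+2kP}\leq C\sqrt{hE}\qquad\text{and}\qquad\abs{P}+\abs{Q}+\abs{\nabla h}\leq C\big(h+\sqrt{hE}\big).
\]
\end{lemma}
\begin{proof}
Fix $y$, and drop it from the notation for $\omega_y$, $\nu_y$ and $\sigma_y$.
Since $\omega$ is closed and coclosed, the symmetric tensor
\[
\Theta(e,e')=\abs{\omega}^2\ip{e,e'}-2\ip{\iota_e\omega,\iota_{e'}\omega}
\]
is divergence free.
Its trace on $\nu^\perp$ is $2k\abs{\omega}^2-2(k\abs{\omega}^2-\abs{\iota_\nu\omega}^2)=2\abs{\iota_\nu\omega}^2$.
Put $P_y=\Theta(\nu,\cdot)$.
Then \eqref{hessian} gives
\begin{equation}\label{divP}
\dv P_y=\ip{\Theta,\nabla\nu}=2(1+\sigma)\abs{\iota_\nu\omega}^2+O(\eps)\abs{\omega}^2.
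\end{equation}

Next, let $e$ run over an orthonormal basis containing $\nu$.
The operator $\nu\wedge\iota_e-e\wedge\iota_\nu$ is skew-symmetric, and vanishes for $e=\nu$.
Splitting $\omega$ into its parts with and without a factor $\nu$, we find
\[
\sum_e\abs{L_e\omega}^2=k^2\abs{\omega}^2+k\big(\abs{\omega}^2-\abs{\iota_\nu\omega}^2\big)+(k+1)\abs{\iota_\nu\omega}^2.
\]
The equations $d\omega=0$ and $d^*\omega=0$ imply $\sum_ee\wedge\iota_\nu\nabla_e\omega=\nabla_\nu\omega$ and $\sum_e\iota_e\nabla_e\omega=0$.
Hence $2\sum_e\ip{\nabla_e\omega,L_e\omega}=(k+1)\nabla_\nu\abs{\omega}^2$, and so
\[
\abs{\cD\omega}^2=\abs{\nabla\omega}^2+(k+1)\nabla_\nu\abs{\omega}^2+k(k+1)\abs{\omega}^2+\abs{\iota_\nu\omega}^2.
\]
The curvature tensor is within $O(\eps)$ of the hyperbolic one, so the Bochner formula reads
\[
\tfrac12\dv\nabla\abs{\omega}^2=\abs{\nabla\omega}^2-k(k+1)\abs{\omega}^2+O(\eps)\abs{\omega}^2.
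\]
Put $Q_y=\frac12\nabla\abs{\omega}^2+(k+1)\abs{\omega}^2\nu$.
Since $\dv\nu=2k(1+\sigma)+O(\eps)$, the last two displays give
\begin{equation}\label{divQ}
\dv Q_y=\abs{\cD\omega}^2-\abs{\iota_\nu\omega}^2+2k(k+1)\sigma\abs{\omega}^2+O(\eps)\abs{\omega}^2.
\end{equation}
Near $y$, the fields $P_y$ and $Q_y$ are bounded and $\sigma$ is integrable, so \eqref{divP} and \eqref{divQ} hold in the sense of distributions on all of $X$.

Let $P=\sum_yP_y$ and $Q=\sum_yQ_y$.
These sums converge locally uniformly by \eqref{elliptic}, and summing \eqref{divP} and \eqref{divQ} proves the first two inequalities.
The other two follow by the Cauchy--Schwarz inequality from
\[
\nabla\abs{\omega}^2=-2k\abs{\omega}^2\nu+O(\abs{\omega}\abs{\cD\omega}),\qquad P_y=\abs{\omega}^2\nu+O(\abs{\omega}\abs{\iota_\nu\omega}).\qedhere
\]
\end{proof}

\subsection*{A slowly varying weight}
Lemma~\ref{fields} already shows that $\int_NE\leq C\eps\int_Nh$.
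We need $\nabla h$ to be small as well, and we arrange this by weighting with a small negative power of $h$.

\begin{proposition}\label{weight}
If $\eps$ is small enough in terms of $n$, then there is a positive function $W$ on $N$ such that $\log W$ is $4n\sqrt\eps$-Lipschitz,
\[
\int_NWh=1,\qquad\text{and}\qquad\int_NW\big(E+\abs{\nabla h}\big)\leq C\eps^{1/4}.
\]
\end{proposition}
\begin{proof}
Put $\delta=\sqrt\eps\leq1/2$, $H=h+\tau$ and $w=\lambda H^{-\delta}$.
We choose the constants $\tau,\lambda>0$ so that
\[
\int_NwH=1\qquad\text{and}\qquad\tau\int_Nw\leq\delta.
\]
This is possible because $\tau H^{-\delta}\leq\tau^{1-\delta}\to0$ as $\tau\to0$, while $\int H^{1-\delta}\geq\int h^{1-\delta}>0$.

We have $\nabla w=-\delta w\nabla h/H$.
By Lemma~\ref{fields}, $\abs{\nabla w}\abs{P+Q}\leq C\delta w(h+E)$.
Testing the inequality for $\dv(P+Q)$ against $w$ therefore gives $\int wE\leq C\eps+C\delta+C\delta\int wE$.
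For small $\delta$, it follows that
\[
\int_NwE\leq C\delta.
\]
Testing the inequality for $\dv P$ against $w$ gives $\int\ip{\nabla w,P}\leq C\eps$.
On the other hand,
\[
\ip{\nabla w,P}=\frac{\delta w}{2kH}\Big(\abs{\nabla h}^2-\ip{\nabla h,\nabla h+2kP}\Big)\geq\frac{\delta w}{4k}\Big(\frac{\abs{\nabla h}^2}{H}-CE\Big).
\]
Thus $\int w\abs{\nabla h}^2/H\leq C\eps/\delta+C\delta\leq C\delta$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{smallw}
\int_Nw\big(E+\abs{\nabla h}\big)\leq C\sqrt\delta.
\end{equation}

It remains to make the weight vary slowly.
Let
\[
\overline H(x)=\max_{z\in X}H(z)e^{-4n\,d(x,z)}\qquad\text{and}\qquad\overline w=\lambda\overline H^{-\delta}.
\]
These functions are $\Gamma$-invariant, $\overline w\leq w$, and $\log\overline w$ is $4n\delta$-Lipschitz.
Suppose that the maximum defining $\overline H(x)$ is attained at $z$.
Then $H(p)\leq e^{4n\,d(p,z)}H(z)$ for all $p$, so \eqref{elliptic} gives $\abs{\nabla H}\leq CH(z)$ on $B(z,1)$.
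Hence $H\geq H(z)/2$ on a ball of radius $c$ about $z$, and
\[
\overline H(x)^{1-\delta}\leq C\int_Xe^{-2n\,d(x,p)}H(p)^{1-\delta}\,dp.
\]
The kernel $e^{-2n\,d(x,p)}$ is symmetric and $\Gamma$-invariant, and its integral in either variable is at most $C$ because $K\geq-2$.
Therefore $\lambda\int_N\overline H^{1-\delta}\leq C\lambda\int_NH^{1-\delta}=C$.
H\"older's inequality now gives
\[
1=\lambda\int_NH^{1-\delta}\leq\Big(\int_N\overline wH\Big)^{1-\delta}\Big(\lambda\int_N\overline H^{1-\delta}\Big)^{\delta}\leq C^\delta\Big(\int_N\overline wH\Big)^{1-\delta}.
\]
So $\int\overline wh\geq\int\overline wH-\delta\geq1/2$ for small $\delta$.
By \eqref{smallw}, the function $W=\overline w/\int\overline wh$ has the required properties.
\end{proof}

\subsection*{An almost invariant bilinear form}
Let $\cF$ be the bundle of oriented orthonormal frames of $N$.
We give it the measure obtained from the volume of $N$ and the Haar probability measure on the fibers.
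Fix an oriented orthonormal frame $u_0$ of $\HH^n$.
This identifies the group of orientation preserving isometries of $\HH^n$ with the frame bundle of $\HH^n$, and splits its Lie algebra as $\mathfrak g=\mathfrak{so}(n)\oplus\R^n$.
Each $\zeta\in\mathfrak g$ defines a vector field on $\cF$: the first summand rotates a frame, and the second transports it along a geodesic.
These vector fields preserve the measure.
On the frame bundle of $\HH^n$, the same construction gives the left invariant vector fields.

A \emph{symbol} is a smooth real function $\varphi(\nu,\alpha)$ on $S^{n-1}\times\Lambda^k\R^n$ that is a quadratic form in $\alpha$.
Evaluation in the frame $u_0$ identifies the space of plane waves with $S^{n-1}\times\Lambda^k\R^n$.
Isometries act on plane waves, linearly in $\alpha$, and hence on symbols by $g\varphi=\varphi\circ g^{-1}$.
This makes the space of symbols a $\mathfrak g$-module.

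For a symbol $\varphi$ and a frame $u:\R^n\to T_xX$ with $x\notin\cY$, put
\[
F_\varphi(u)=\sum_{y\in\cY}\varphi\big(u^{-1}\nu_y(x),u^{-1}\omega_y(x)\big).
\]
This function descends to $\cF$, and $\abs{F_\varphi}\leq C_\varphi h$.
Define a positive semidefinite symmetric bilinear form on symbols by
\[
q_N(\varphi,\psi)=\int_{\cF}\frac{WF_\varphi F_\psi}{h},
\]
where the integrand is taken to be zero if $h=0$.
Note that $\abs{q_N(\varphi,\psi)}\leq C_\varphi C_\psi$.

\begin{proposition}\label{invariant}
For all $\zeta\in\mathfrak g$ and all symbols $\varphi$ and $\psi$,
\[
\abs{q_N(\zeta\varphi,\psi)+q_N(\varphi,\zeta\psi)}\leq C_{\zeta,\varphi,\psi}\,\eps^{1/8}.
\]
\end{proposition}
\begin{proof}
The coordinates of a plane wave in the frame $gu_0$ are those of its image under $g^{-1}$ in the frame $u_0$.
So for a plane wave $(\nu,\alpha)$, the derivative of $u\mapsto\varphi(u^{-1}\nu,u^{-1}\alpha)$ along $\zeta$ is $(\zeta\varphi)(u^{-1}\nu,u^{-1}\alpha)$.
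If $\zeta\in\mathfrak{so}(n)$, the same formula holds exactly for $(\nu_y,\omega_y)$.
If $\zeta\in\R^n$, then the derivative is computed by the chain rule from the covariant derivatives of $\nu_y$ and $\omega_y$.
By \eqref{hessian}, these differ from the right sides of \eqref{wave} by $O(\sigma_y+\eps)$ and by $\cD\omega_y$, respectively.
Summing over $y$, we get
\[
\abs{\zeta F_\varphi-F_{\zeta\varphi}}\leq C_{\zeta,\varphi}\big(\eps h+E+\sqrt{hE}\big).
\]

The function $F_\varphi$ is bounded, is $C^1$ away from one fiber of $\cF$, and has integrable derivative.
That fiber has codimension $n\geq3$, so for $\tau>0$ the derivative of $WF_\varphi F_\psi/(h+\tau)$ along $\zeta$ has integral zero.
Expanding this derivative and letting $\tau\to0$, we bound the quantity in the proposition by
\[
C_{\zeta,\varphi,\psi}\int_N\Big(\abs{\nabla W}h+W\big(\abs{\nabla h}+\eps h+E+\sqrt{hE}\big)\Big).
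\]
Proposition~\ref{weight} and the Cauchy--Schwarz inequality finish the proof.
\end{proof}

\section{Proof for pinched manifolds}
We now prove Theorem~\ref{B}.
Donnelly and Xavier \cite{dx} showed that a complete, simply connected $n$-manifold with $-1\leq K\leq-\lambda^2<0$ has no non-zero $L^2$-harmonic $j$-forms if $2j<(n-1)\lambda$.
By Poincar\'e duality, this leaves only the case $n=2k+1$ and $j=k$.

Suppose that the theorem fails in this case.
After passing to components and orientation covers, we obtain manifolds $N_i$ as in Section~\ref{forms}, with pinching constants $\eps\to0$ and $\bt_k(N_i)\neq0$.
We suppress the index $i$, and write $\lim$ for the limit along a fixed non-principal ultrafilter.
By Proposition~\ref{invariant}, $q=\lim q_{N_i}$ is a positive semidefinite form on symbols with respect to which $\mathfrak g$ acts by skew-symmetric operators.

We will estimate the size of the products $\omega_y\wedge\omega_{y'}$ at points from which $y$ and $y'$ are seen in nearly the same direction.
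The invariance of $q$ gives a lower bound, and Stokes' theorem gives an incompatible upper bound.

\subsection*{Gaussian symbols}
Use the model $\HH^n=\R^{2k}\times(0,\infty)$, with $u_0$ the standard frame at $(0,1)$.
The form of a plane wave with source $z\in\R^{2k}$ is the pullback of a constant form under the inversion in the unit sphere about $z$.
Let $\beta\in\Lambda^k\R^{2k}$ be the restriction of this constant form to $\R^{2k}$.
The value $(\nu,\alpha)$ of the wave in the frame $u_0$ is related to $(z,\beta)$ by
\begin{equation}\label{coordinates}
\nu=\frac{(-2z,\,1-\abs{z}^2)}{1+\abs{z}^2},\qquad\beta=(1+\abs{z}^2)^k\,(R_z\alpha)|_{\R^{2k}},
\end{equation}
where $R_z$ is the reflection of $\R^n$ in the hyperplane orthogonal to $(-z,1)$.
Since $R_z\nu=(0,-1)$, we have
\begin{equation}\label{normbeta}
\abs{\beta}^2=(1+\abs{z}^2)^{2k}\big(\abs{\alpha}^2-\abs{\iota_\nu\alpha}^2\big).
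\end{equation}
The translation by $b\in\R^{2k}$, a rotation $g\in SO(2k)$, and the dilation by $\lambda>0$ send $(z,\beta)$ to $(z+b,\beta)$, $(gz,g\beta)$, and $(\lambda z,\lambda^k\beta)$, respectively.

For $s>0$, let $\gamma_s(z)=(2\pi s^2)^{-k}e^{-\abs{z}^2/2s^2}$.
For a symmetric operator $B$ on $\Lambda^k\R^{2k}$, put
\[
\varphi_{s,B}=\gamma_s(z)\ip{B\beta,\beta}.
\]
The formulas \eqref{coordinates} are rational in $z$, so this extends by zero to a smooth function across $z=\infty$.
Thus it is a symbol.
The next lemma is an infinitesimal form of the Mautner phenomenon.

\begin{lemma}\label{mautner}
If $B$ is orthogonal, for the trace form, to all $SO(2k)$-invariant symmetric operators, then $q(\varphi_{s,B},\varphi_{s,B})=0$.
\end{lemma}
\begin{proof}
Call a symbol $\psi$ \emph{null} if $q(\psi,\psi)=0$.
The null symbols form the radical of $q$, which is a $\mathfrak g$-submodule.
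Let $A\in\mathfrak g$ generate the dilations, let $T_1,\dots,T_{2k}$ generate the translations, and let $T'_1,\dots,T'_{2k}$ generate the opposite horospherical subgroup, so that $[A,T'_l]=-T_l'$.

First let $B$ be any symmetric operator, and put $\varphi=\varphi_{s,B}$.
The dilation by $\lambda$ takes $\varphi_{s,B}$ to $\varphi_{\lambda s,B}$, so the heat equation for $\gamma_s$ says that
\[
A\varphi=s^2\sum_lT_l^2\varphi.
\]
By skew-symmetry, $0=q(A\varphi,\varphi)=-s^2\sum_lq(T_l\varphi,T_l\varphi)$.
So each $T_l\varphi$ is null, and hence so is $A\varphi$.
Then $AT'_l\varphi=-T'_l\varphi$ modulo null symbols, and
\[
0=q(AT'_l\varphi,T'_l\varphi)=-q(T'_l\varphi,T'_l\varphi).
\]
The elements $T_l$ and $T'_l$ generate $\mathfrak g$, so $\zeta\varphi$ is null for every $\zeta\in\mathfrak g$.

In particular, $\zeta\varphi_{s,B}=\varphi_{s,[\zeta,B]}$ is null for $\zeta\in\mathfrak{so}(2k)$.
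The operators $[\zeta,B]$ span the orthogonal complement of the invariant symmetric operators, which proves the lemma.
\end{proof}

\subsection*{The lower bound}
For a frame $u$ at $x\in X$, let $(z_y,\beta_y)$ correspond to $(u^{-1}\nu_y(x),u^{-1}\omega_y(x))$ under \eqref{coordinates}.
These are defined for almost every $u$.
The quantity we estimate is the function on $\cF$ given by
\[
I_s(u)=\Big(\sum_{y,y'\in\cY}\gamma_s(z_y)\gamma_s(z_{y'})\abs{\beta_y\wedge\beta_{y'}}^2\Big)^{1/2}.
\]
Write $\int du$ for the average over the frames at a fixed point $x$.
Under this average, $u^{-1}\nu_y$ is uniformly distributed on the sphere, so $z_y$ has density $c_0(1+\abs{z}^2)^{-2k}$, where $c_0>0$ depends only on $n$.
Together with \eqref{normbeta}, this gives, for every measurable $J\subset\R^{2k}$,
\begin{align}
\int\gamma_s(z_y)\,du&\leq c_0,\label{avg1}\\
\int1_J(z_y)\gamma_s(z_y)\abs{\beta_y}^2\,du&=c_0\big(\abs{\omega_y}^2-\abs{\iota_{\nu_y}\omega_y}^2\big)\int_J\gamma_s.\label{avg2}
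\end{align}

\begin{proposition}\label{lower}
There is a constant $c>0$, depending only on $n$, such that $\lim\int_{\cF}WI_s\geq c$ for every $s>0$.
\end{proposition}
\begin{proof}
Consider the positive semidefinite operator $\rho(u)=\sum_y\gamma_s(z_y)\,\beta_y\otimes\beta_y$ on $\Lambda^k\R^{2k}$.
Write $\rho=\rho_0+\rho_1$, where $\rho_0$ is $SO(2k)$-invariant and $\rho_1$ is orthogonal to the invariant symmetric operators.
We have $\tr(B\rho)=F_{\varphi_{s,B}}$, and $\int_{\cF}W\abs{F_\varphi}\leq q_N(\varphi,\varphi)^{1/2}$ for every symbol $\varphi$.
So Lemma~\ref{mautner} gives
\[
\lim\int_{\cF}W\norm{\rho_1}=0,
\]
where $\norm{\cdot}$ is the Hilbert--Schmidt norm.

The complexification of $\Lambda^k\R^{2k}$ is the sum of two inequivalent irreducible representations of $SO(2k)$, namely the eigenspaces of the Hodge star $*$.
By Schur's lemma, $\rho_0$ commutes with $*$.
Since $\abs{\beta\wedge\beta'}=\abs{\ip{{*}\beta,\beta'}}$, we obtain
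\[
I_s^2=\ip{\rho,{*}\rho{*}^{-1}}=\norm{\rho_0}^2+\ip{\rho_1,{*}\rho_1{*}^{-1}}\geq\norm{\rho_0}^2-\norm{\rho_1}^2.
\]
Also $\tr\rho_0=\tr\rho$, so $I_s\geq\norm{\rho_0}-\norm{\rho_1}\geq c\tr\rho-\norm{\rho_1}$.
Finally, \eqref{avg2} gives $\int_{\cF}W\tr\rho\geq c_0\int_NW(h-E)$, which tends to $c_0$ by Proposition~\ref{weight}.
\end{proof}

\subsection*{The upper bound}
The $2k$-form $\omega_y\wedge\omega_{y'}$ is closed and integrable, and $X$ is complete.
So Stokes' theorem, applied with cutoff functions, gives
\begin{equation}\label{stokes}
\int_Xdf\wedge\omega_y\wedge\omega_{y'}=0
\end{equation}
for every bounded Lipschitz function $f$.
We will take $f$ to be a cutoff function for a thin truncated cone.

\begin{proposition}\label{upper}
For every $a\in(0,1/4)$ there is an $s>0$ such that $\lim\int_{\cF}WI_s\leq Ca$.
\end{proposition}
\begin{proof}
We use parameters $\eta$, $\theta$, $\ell$ and $s$, chosen in this order and independently of $i$.
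The number $\eta\in(0,1/3)$ depends only on $a$ and $n$, and is specified at the end of the proof.
Put $R=2\log(1/\eta)>2$.

\emph{Step 1: Restricting the sum.}
Let $u$ be a frame at $x\in X$ with last vector $v$.
Put $o=\exp_x(-\ell v)$, $r=d(o,\cdot)$ and $\nu_o=\nabla r$, and let
\[
\cY(u)=\{y\in\cY:\abs{z_y}\leq\theta\text{ and }d(x,y)\geq\ell\}.
\]
For $y\in\cY(u)$, we have $\abs{\nu_y-\nu_o}\leq2\theta$ at $x$ by \eqref{coordinates}.
Both vector fields satisfy \eqref{hessian}.
If $\ell\geq R+1$, then Gronwall's inequality along geodesics from $x$ gives
\[
\abs{\nu_y-\nu_o}\leq Ce^{2R}\big(\theta+\eps+\coth(\ell-R)-1\big)\quad\text{on }B(x,R).
\]
Choose $\theta\in(0,a]$ so small and $\ell$ so large that, for all small $\eps$,
\begin{equation}\label{aligned}
\abs{\nu_y-\nu_o}\leq\eta\quad\text{on }B(x,R)\text{ for all }y\in\cY(u).
\end{equation}
Then choose $s$ so small that $\int_{\abs{z}>\theta}\gamma_s\leq a^2$.
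Abbreviate $\gamma_y=\gamma_s(z_y)$, and put
\[
I'(u)=\Big(\sum_{y,y'\in\cY(u)}\gamma_y\gamma_{y'}\abs{v\wedge\omega_y(x)\wedge\omega_{y'}(x)}^2\Big)^{1/2}.
\]

To compare $I'$ with $I_s$, let $\beta'_y=(u^{-1}\omega_y(x))|_{\R^{2k}}$ for $y\in\cY(u)$, and let $\beta'_y=0$ otherwise.
Then $I'$ is obtained from $I_s$ by replacing each $\beta_y$ with $\beta_y'$, so
\[
\abs{I_s-I'}\leq C\Big(\sum_y\gamma_y\abs{\beta_y-\beta_y'}^2\Big)^{1/2}\Big(\sum_y\gamma_y\big(\abs{\beta_y}^2+\abs{\beta'_y}^2\big)\Big)^{1/2}.
\]
By \eqref{avg1} and \eqref{avg2}, the average of the second sum over the frames at $x$ is at most $Ch$.
The average of the first sum has three parts.
\begin{itemize}
\item For $y\in\cY(u)$, we have $\abs{\beta_y-\beta'_y}\leq C\theta\abs{\omega_y}$ by \eqref{coordinates}. These terms contribute at most $Ca^2h$.
\item The terms with $\abs{z_y}>\theta$ contribute at most $Ca^2h$, by the choice of $s$.
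\item The terms with $d(x,y)<\ell$ contribute at most $C_\ell E$, since for them $\sigma_y\geq\coth\ell-1$.
\end{itemize}
So the Cauchy--Schwarz inequality and Proposition~\ref{weight} give
\begin{equation}\label{truncation}
\lim\int_{\cF}W\abs{I_s-I'}\leq Ca.
\end{equation}

\emph{Step 2: Applying Stokes' theorem.}
For a point $p$ with $r(p)\geq\ell$, let $\pi(p)$ be the point of the segment $[o,p]$ at distance $\ell$ from $o$.
On the set of such points, put
\[
f_1=\min\Big(1,\frac{r-\ell}{a}\Big),\qquad f_2=\max\Big(0,1-\frac{d(x,\pi(\cdot))}{a}\Big).
\]
Extend $f=f_1f_2$ by zero to $X$.
It is bounded and Lipschitz, and is supported in
\[
U=\{p:r(p)\geq\ell\text{ and }d(x,\pi(p))\leq a\}.
\]
By \eqref{stokes},
\begin{equation}\label{capside}
\int_Uf_2\,df_1\wedge\omega_y\wedge\omega_{y'}=-\int_Uf_1\,df_2\wedge\omega_y\wedge\omega_{y'}.
\end{equation}

On the left, $f_2\,df_1=\mu\nu_o$ for a function $\mu\geq0$ supported within distance $2a$ of $x$.
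The map $\pi$ is the nearest point projection to a convex ball, so it is $1$-Lipschitz.
Hence $\mu\geq1/(2a)$ on the ball of radius $a/2$ about $\exp_x(av/2)$, and $\int\mu\geq ca^{n-1}$.
We also have $\abs{\nabla\nu_o}\leq C$ on $B(x,1)$.
By \eqref{elliptic}, the left side of \eqref{capside}, divided by $\int\mu$, therefore differs from the number ${*}(v\wedge\omega_y(x)\wedge\omega_{y'}(x))$ by at most
\[
Ca\,\norm{\omega_y}_{L^2(B(x,2))}\norm{\omega_{y'}}_{L^2(B(x,2))}.
\]

On the right, Jacobi field comparison gives $\abs{d\pi}\leq\sinh\ell/\sinh r\leq e^{\ell-r}$.
On $U$ we have $d(x,p)\leq a+r(p)-\ell$, so $\abs{df_2}\leq Ca^{-1}e^{-d(x,p)}$.
Since $df_2(\nu_o)=0$, contracting with $\nu_o$ shows that the integrand has norm at most
\[
Ca^{-1}e^{-d(x,p)}\big(\abs{\iota_{\nu_o}\omega_y}\abs{\omega_{y'}}+\abs{\omega_y}\abs{\iota_{\nu_o}\omega_{y'}}\big).
\]

With $u$ still fixed, let $\Omega=(\gamma_y^{1/2}\omega_y)_{y\in\cY(u)}$, a form on $X$ with values in a Hilbert space.
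Multiply these estimates by $(\gamma_y\gamma_{y'})^{1/2}$ and apply Minkowski's inequality to the sum over pairs $(y,y')$.
The result is
\[
I'(u)\leq Ca\int_{B(x,2)}\abs{\Omega}^2+C_a\int_Ue^{-d(x,p)}\abs{\Omega}\abs{\iota_{\nu_o}\Omega}\,dp.
\]
Put $g_y=\eta\abs{\omega_y}^2+\eta^{-1}\abs{\iota_{\nu_y}\omega_y}^2$.
On $B(x,R)$, \eqref{aligned} implies that $\abs{\Omega}\abs{\iota_{\nu_o}\Omega}\leq2\sum_{y\in\cY(u)}\gamma_yg_y$.
Outside this ball, we use $\abs{\iota_{\nu_o}\Omega}\leq\abs{\Omega}$ and $e^{-d(x,p)/2}\leq\eta$.
Thus
\begin{equation}\label{pointwise}
I'(u)\leq\sum_{y\in\cY(u)}\gamma_y\Big(Ca\int_{B(x,2)}\abs{\omega_y}^2+C_a\int_Ue^{-d(x,p)/2}g_y(p)\,dp\Big).
\end{equation}

\emph{Step 3: Averaging.}
We claim that $d(x,[y,p])\leq2$ whenever $y\in\cY(u)$ and $p\in U$.
This is clear if $p=\pi(p)$.
Otherwise, the directions from $\pi(p)$ to $p$ and to $y$ are $\nu_o$ and $-\nu_y$, and these make an obtuse angle by \eqref{aligned}.
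In a CAT$(-1)$ space, an obtuse vertex of a triangle lies within $\log(1+\sqrt2)<1$ of the opposite side.
Since $d(x,\pi(p))\leq a$, the claim follows.

So in \eqref{pointwise} we may replace $U$ by $\{p:d(x,[y,p])\leq2\}$, and then $\cY(u)$ by $\cY$.
After this, only $\gamma_y$ depends on the choice of frame at $x$, and its average is bounded by \eqref{avg1}.
For small $\eps$, Proposition~\ref{weight} gives $W(x)\leq e^{d(x,p)/4}W(p)$.
Multiply by $W(x)$ and integrate over a fundamental domain $X_0$ for $\Gamma$.
The first term contributes at most $Ca\int_NWh=Ca$.
The second contributes at most
\[
C_a\int_{x\in X_0}\int_{p\in X}\sum_{y\in\cY}1_{\{d(x,[y,p])\leq2\}}\,e^{-d(x,p)/4}\,W(p)g_y(p)\,dp\,dx.
\]
The sum is invariant under the diagonal action of $\Gamma$ on pairs $(x,p)$, so we may integrate over $p\in X_0$ and $x\in X$ instead.
The $2$-neighborhood of $[y,p]$ is covered by balls of radius $3$ centered at the points of $[y,p]$ at integer distances from $p$.
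So the integral of $e^{-d(x,p)/4}$ over this neighborhood is at most $C$, and we conclude that
\[
\int_{\cF}WI'\leq Ca+C_a\int_NW\big(\eta h+\eta^{-1}E\big).
\]
The constant $C_a$ does not depend on $\eta$, $\theta$, $\ell$ or $s$, so we can choose $\eta$ at the outset with $C_a\eta\leq a$.
Since $\int_NWE\to0$, this gives $\lim\int_{\cF}WI'\leq Ca$.
Together with \eqref{truncation}, this proves the proposition.
\end{proof}

For small $a$, Propositions~\ref{lower} and~\ref{upper} contradict each other.
So the sequence $N_i$ does not exist, and Theorem~\ref{B} is proved. \qed

\end{document}
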